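\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amssymb}
\newenvironment{proof}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Rn}{\mathbf{R}^n}
\newcommand{\Sn}{\mathbf{S}^n}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1.}}

\title{Capacitary Tests for Singular Yamabe Metrics of Every Sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\noindent{\sc abstract}.
We describe all open subsets of a closed Riemannian manifold of dimension $n\ge3$ which carry a complete conformal metric of constant scalar curvature, for each of the three signs. For negative curvature the criterion is the Wiener test found by Labutin on the sphere. For positive curvature the Yamabe constant must be positive and the complement must have zero Bessel capacity $C_{1+2/n,\,n/2}$. These two conditions are also sufficient, with the single exception of the once punctured round sphere. This answers the question of Schoen and Yau.

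\begin{center}
{\bf AMS subject classification: 35J61, 53C18, 31C45}
\end{center}

\section{Introduction}

\subsection{Singular Yamabe problem}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge3$. Let $K\subset M$ be compact, $K\ne\emptyset$, $K\ne M$, and put $\Omega=M\setminus K$. For $R\in\{-1,0,1\}$ the singular Yamabe problem asks for a smooth $u>0$ such that
\begin{equation}\label{problem}
\begin{gathered}
-\frac{4(n-1)}{n-2}\Delta u+R(g)u=R\,u^{(n+2)/(n-2)}\quad\text{in }\Omega,\\
u^{4/(n-2)}g\ \text{ is complete on each component of }\Omega .
\end{gathered}
\end{equation}
The question of which sets $K$ are admissible comes from the works of Loewner and Nirenberg \cite{LN} and of Schoen and Yau \cite{SY}; see also \cite[\#36]{Yau}. We recall what is known.

For $R=-1$, Aviles and McOwen \cite{AM} showed that a smooth submanifold $K$ is admissible exactly when its dimension exceeds $(n-2)/2$. On the round sphere $\Sn$, Labutin \cite{Lab} characterised all admissible sets by a Wiener test. He announced an extension to other manifolds, of which we know no published proof. He also asked how the vanishing of his capacity is related to the cases $R\ge0$.

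For $R=0$, smooth $K$ were treated in \cite{KN}. Karakhanyan \cite{Kar} proved that on $\Sn$ the problem is solvable if and only if $C_{1+2/n,\,n/2}(K)=0$. On a general manifold, Ma and Qing \cite{MQ} derived the bound $\dim_HK\le(n-2)/2$ from $R\ge0$.

For $R=1$ no characterisation was known, even on the sphere. Schoen \cite{Sch} solved the problem on $\Sn$ for finite sets of at least two points. Mazzeo and Pacard \cite{MP1,MP2} and Pacard \cite{Pac} treated smooth submanifolds of dimension at most $(n-2)/2$. The strongest results are recent. Li and Zhang \cite{LZ} proved existence for every closed $K\subset\Sn$ with at least two points and $\dim_HK<(n-2)/2$. Chen and Ma \cite{CM} proved existence on every manifold with positive Yamabe constant when $K$ is finite and has at least two points. The case of one point is announced in \cite{H2}.

\subsection{Main theorem}

Throughout the paper
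\[
d=\frac{n-2}2,\qquad q=\frac{n+2}{n-2}=1+\frac2d,\qquad q'=\frac{n+2}4 .
\]
Let $\mathcal J_\alpha$ be the Bessel kernel, and let
\[
C_{\alpha,p}(E)=\inf\{\|f\|_{L^p}^p\colon f\ge0,\ \mathcal J_\alpha*f\ge1\text{ on }E\}
\]
be the Bessel capacity. We use two of these capacities, computed in charts:
\[
\cC=C_{2,\,(n+2)/4},\qquad \cC_*=C_{1+2/n,\,n/2}.
\]
The conditions below do not depend on the charts. By $Y(M,[g])$ we denote the Yamabe constant.

\begin{theorem}\label{main}
Let $M$, $g$, $K$ be as above.

\noindent (i) Problem \eqref{problem} with $R=-1$ is solvable if and only if, for every $p\in K$,
\begin{equation}\label{wiener}
\int_0\left(\frac{\cC(K\cap\overline B(p,r))}{\cC(B(p,r))}\right)^{2/(n-2)}\frac{dr}r=+\infty .
\end{equation}

\noindent (ii) Problem \eqref{problem} with $R=0$ is solvable if and only if
\begin{equation}\label{polar}
Y(M,[g])>0\quad\text{and}\quad\cC_*(K)=0 .
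\end{equation}
Moreover, \eqref{polar} holds whenever $\Omega$ has a complete conformal metric of nonnegative scalar curvature.

\noindent (iii) Problem \eqref{problem} with $R=1$ is solvable if and only if \eqref{polar} holds and $(M,K)$ is not conformally the round sphere with one marked point.
\end{theorem}

For $M=\Sn$, part (i) is the main theorem of \cite{Lab}, and the first statement of (ii) is that of \cite{Kar}. Part (iii) is our principal result. It contains the existence statements of \cite{LZ} and \cite{CM}. The positive mass theorem enters only in (iii), and only when $K$ is finite and $M$ is not conformally round.

Several ideas in the proof come from earlier work. The proof of (i) follows the plan of \cite{Lab}, and integration over rays is used in \cite{Lab,Kar,MQ}. Ends made of chains of spheres go back to \cite{Sch}. Li and Zhang \cite{LZ} insert successive finite families of ends. Each family adds a fixed amount of length and is controlled by an inequality like \eqref{MV} below. Our construction has the same outline. The three regimes in Lemma~\ref{bubble} appear in \cite{CM}, and the underlying quadratic form is studied in \cite{KMS,H1}.

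Two new points make the sharp result possible. First, we take the masses of the ends from a discrete equilibrium measure for $\cC_*$. Second, we obtain all the ends at once from the Schauder--Tychonoff theorem. Hence no nondegeneracy has to be propagated, and no hypothesis on the Weyl tensor is needed.

\subsection{Examples}

\begin{example}\rm
Sets of $\sigma$-finite Hausdorff $d$-measure have $\cC_*(K)=0$ \cite[Theorem 5.1.9]{AH}. So if $Y(M,[g])>0$, every such compact set with at least two points is admissible for $R=1$. This includes all compact countable unions of Lipschitz submanifolds of dimension at most $(n-2)/2$.
\end{example}

\begin{example}\rm
Let $K\subset\Sn$ be the Cantor set whose $j$th generation consists of $2^{nj}$ cubes of side $l_j$, where $l_j^d=2^{-nj}j^\beta$ for large $j$. Its natural measure $\mu$ satisfies $\mu(B(p,l_j))\asymp l_j^dj^{-\beta}$ for $p\in K$. By (C1) and (C2) of section~\ref{capacity}, $\cC_*(K)=0$ exactly when $\beta\le d$. For $\beta>d/2$, applying (C3) and (C4) to the restriction of $\mu$ to one cube gives
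\[
\cC(K\cap\overline B(p,Cl_j))\gtrsim l_j^d\,j^{-d/2}.
\]
Then \eqref{wiener} holds, since $\sum j^{-1/2}=\infty$. Thus for $d/2<\beta\le d$ {\it the same domain carries complete conformal metrics of constant scalar curvature $-1$, $0$ and $1$}.

This also answers the question in \cite{Lab}. The condition $\cC(K)=0$ implies $\cC_*(K)=0$ \cite[Theorem 5.5.1]{AH}. So on $\Sn$ it is sufficient for $R=0$, and for $R=1$ unless $K$ is a point. It is not necessary for either.
\end{example}

\subsection{Organisation of the paper}

Section 2 collects facts about the equation and the capacities. Section 3 contains the capacitary estimates. In section 4 we construct a single end of positive curvature in a form that tolerates perturbations. Theorem~\ref{main} is proved in section 5.

We write $|x-y|$ for the distance in $M$, and $1_E$ for the indicator of $E$. We put $r_j=2^{-j}$ and $S_j=\{r_j\le|x-p|\le2r_j\}$, where the centre $p$ is clear from the context. The symbols $\lesssim$, $\gtrsim$, $\asymp$ hide constants which depend on $(M,g)$ and on the data named in each proof.

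\section{Preliminaries on the equation and capacity}

\subsection{Equation on the manifold and in space}

Put
\[
L=L_g=\frac1{n(n-2)}\Big(-\Delta+\frac{n-2}{4(n-1)}R(g)\Big).
\]
Then $R(u^{2/d}g)=4n(n-1)u^{-q}Lu$ and $L_{\varphi^{2/d}g}(u/\varphi)=\varphi^{-q}L_gu$. After multiplying $u$ by a constant, the equation in \eqref{problem} becomes $Lu=Ru^q$.

The Euclidean operator $L_0$ has the fundamental solution $G_0=a^{-1}|z|^{-2d}$, where $a=\int_{\Rn}(1+|z|^2)^{-dq}$. If $Y(M,[g])>0$, then $L$ has an inverse $G$. Its kernel satisfies $G(x,y)\asymp|x-y|^{-2d}$, and $a|x-y|^{2d}G(x,y)\to1$ at the diagonal. Since $G(x,y)G(y,z)\lesssim G(x,z)(G(x,y)+G(y,z))$, we have
\begin{equation}\label{3G}
G(f\,G\mu)\lesssim(\sup Gf)\,G\mu\qquad\text{for }f\ge0,\ \mu\ge0 .
\end{equation}
Also, with $r$ the distance to a point,
\begin{equation}\label{power}
G\big((\lambda+r)^{-\beta-2}\big)\lesssim(\lambda+r)^{-\beta}\qquad\text{for }0<\beta<2d .
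\end{equation}
For any sign of $Y(M,[g])$, the operator $L$ is coercive on a small ball $B$. Its Dirichlet Green function $G_B$ obeys the same upper bound, and the same lower bound away from $\partial B$.

For $\alpha=(\lambda,y)\in(0,\infty)\times\Rn$ define the {\it bubble} $U_\alpha$ and the vector $Z_\alpha$ by
\[
U_\alpha(z)=\lambda^{-d}(1+|z/\lambda-y|^2)^{-d},\qquad
\partial_\alpha=(\lambda\partial_\lambda,\nabla_y),\qquad Z_\alpha=\partial_\alpha U_\alpha .
\]
Then $L_0U_\alpha=U_\alpha^q$. A solution of $L_0\phi=qU_\alpha^{q-1}\phi$ with $|\phi|\lesssim U_\alpha$ corresponds to a first spherical harmonic on $\Sn$. Hence it is a combination of the $n+1$ components of $Z_\alpha$. Let $Y_\alpha$ be the basis of the span of the components of $U_\alpha^{q-1}Z_\alpha$ normalised by $\int Y_\alpha\otimes Z_\alpha=a\,\mathrm{Id}$. Put $\cK_\alpha f=qU_\alpha^{q-1}G_0f$.

\begin{lemma}\label{linear}
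Let $\alpha=(1,y)$, $|y|\le y_*$. Take either
\[
\varpi=1+|z|^{-2d},\quad D=\{1/T\le|z|\le T\},
\]
or, with $0<\gamma<2d$,
\[
\varpi=(1+|z|)^{\gamma-2d},\quad D=\{|z|\le T\}.
\]
Put $\|f\|=\sup|f|/(U_\alpha^{q-1}\varpi)$. For large $T$ and every bounded $F$ on $D$ there is a unique pair $(f,c)$, with $f$ bounded and supported in $D$ and $c\in\mathbf R^{n+1}$, such that
\[
f-\cK_\alpha f=F-c\cdot Y_\alpha\ \text{ in }D,\qquad\int fZ_\alpha=0 .
\]
Moreover $\|f\|+|c|\lesssim\|F\|$ uniformly in $T$, and $c=a^{-1}\int_DFZ_\alpha+o(1)\|F\|$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Direct integration shows that $G_0(U_\alpha^{q-1}\varpi)\lesssim\varpi$ everywhere. As $T\to\infty$, the same function is $o(1)\varpi$ off $D$, and $G_0(1_{\Rn\setminus D}U_\alpha^{q-1}\varpi)=o(1)\varpi$ everywhere. So $\cK_\alpha$ is the norm limit of the compact operators $1_D\cK_\alpha1_D$. Also $\|1_{\Rn\setminus D}Y_\alpha\|\to0$.

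If $f=\cK_\alpha f$, iteration gives $|G_0f|\lesssim U_\alpha$, so $f$ lies in the span of $Y_\alpha$. The range of $\mathrm{Id}-\cK_\alpha$ is annihilated by $Z_\alpha$. By the Fredholm alternative, the map $(f,c)\mapsto(f-\cK_\alpha f+c\cdot Y_\alpha,\int fZ_\alpha)$ is an isomorphism. The truncated problem is a small perturbation of it. Pairing the equation with $Z_\alpha$ gives the formula for $c$.
\end{proof}

\subsection{Capacity}\label{capacity}

The Wolff potential associated with $\cC_*$ is
\[
\cW\mu(p)=\int_0^1\left(\frac{\mu(B(p,r))}{r^d}\right)^{1/d}\frac{dr}r .
\]
We use the following facts from \cite[Chapters 2--6]{AH}. They pass to $M$ through a finite atlas. Measures are nonnegative and finite.

\smallskip
\noindent(C1) A compact set has $\cC_*(E)>0$ if and only if it carries a measure $\mu\ne0$ with $\int\cW\mu\,d\mu<\infty$.

\noindent(C2) For every $\mu$, $\cC_*(\{\cW\mu=\infty\})=0$.

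\noindent(C3) Wolff's inequality holds, both for $G\mu$ and for $\mathcal J_2*\mu$:
\[
\int(G\mu)^q\lesssim\iint_0^1\left(\frac{\mu(B(p,r))}{r^d}\right)^{2/d}\frac{dr}r\,d\mu(p).
\]

\noindent(C4) For compact $E$, $\cC(E)^{1/q'}=\sup\mu(E)/\|\mathcal J_2*\mu\|_{L^q}$, the supremum being over measures on $E$. Some such measure satisfies $\mu(E)=\int(\mathcal J_2*\mu)^q=\cC(E)$. Also $\cC(B(p,r))\asymp r^d$.

\noindent(C5) If $E\subset S_j$ is compact and $m>\cC(E)$, there is $\varphi\in C_0^\infty(\{r_j/2<|x-p|<4r_j\})$ with $0\le\varphi\le1$, $\varphi=1$ near $E$, and
\[
\int\big(|\nabla^2\varphi|+|\nabla\varphi|^2+r_j^{-1}|\nabla\varphi|\big)^{q'}\lesssim m .
\]

\noindent(C6) For $E$ in a small ball, the Hausdorff content satisfies $\mathcal H^{n-1}_\infty(E)\lesssim\cC(E)^{(n-1)/d}$.
\smallskip

For (C5) and (C6) see also \cite[Section 2]{Lab}.

\subsection{An estimate}

A metric in $\Omega$ is complete if and only if every curve leaving all compact subsets of $\Omega$ has infinite length. Such a curve accumulates at some $p\in K$, and so it crosses all small spheres about $p$. Therefore $u^{2/d}g$ is complete provided that
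\begin{equation}\label{complete}
\int_0\ \inf\{u(x)^{1/d}\colon x\in\Omega,\ |x-p|=r\}\,dr=+\infty\qquad\text{for all }p\in K .
\end{equation}
The next lemma serves in the opposite direction. Put $s=\max(1,1/d)$, and note that $s<n/(n-2)$.

\begin{lemma}\label{rays}
Let $m_j\ge0$ and $\sum m_j^{1/d}/r_j<\infty$. Suppose that $f\ge0$ satisfies, for all large $l$,
\begin{equation}\label{shell}
\Big(r_l^{-n}\int_{S_l}f^s\Big)^{1/s}\le C\Big(1+\sum_j\frac{m_j}{(r_j+r_l)^{2d}}\Big).
\end{equation}
Then $f^{1/d}$ is integrable near $p$ along almost every geodesic ray from $p$.
\end{lemma}

\begin{proof}
Put $\theta_j=m_j^{1/d}/r_j$. Then $r_l^dm_j(r_j+r_l)^{-2d}\le\theta_j^d2^{-d|j-l|}$. By H\"older's inequality,
\[
r_l^{1-n}\int_{S_l}f^{1/d}\lesssim r_l+\sum_j\theta_j2^{-|j-l|/2}.
\]
Sum over $l$ and pass to polar coordinates.
\end{proof}

\section{Capacitary estimates}

The first theorem supplies the positions and sizes of the ends for $R\ge0$. Its constants depend only on $(M,g)$.

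\begin{theorem}\label{equil}
Let $Y(M,[g])>0$. Let $E\subset M$ be nonempty, with $\cC_*(\overline E)=0$. Let $T\ge1$ and $0<\delta\le1/(10T)$. For every small dyadic $\rho$ there is a finite sum $\nu=\sum\lambda_i^d\,\delta_{x_i}$ of point masses, with $x_i\in E$ and $\lambda_i>0$, such that $\nu(M)\to0$ as $\rho\to0$, and
\begin{gather}
|x_i-x_j|\ge\rho\ \ (i\ne j),\qquad\lambda_i\le\delta\rho,\qquad\nu(B(p,r))\lesssim(\delta r)^d\ \ (r\ge\rho),\label{sparse}\\
\int_\rho^\infty\nu(B(p,r))^{1/d}\,\frac{dr}{r^2}\gtrsim\delta\qquad\text{for all }p\in E .\label{gain}
\end{gather}
Put $w_i=\lambda_i^d(T\lambda_i+|\cdot-x_i|)^{-2d}$. If $w$ is the sum of any subfamily of the $w_i$, then
\begin{equation}\label{MV}
G(w^q)\lesssim T^{-2}w .
\end{equation}
\end{theorem}

\begin{proof}
{\bf 1.} Embed $M$ in a Euclidean space. Let $Q$ run over the half-open dyadic cubes of that space with side $l_Q\in[\rho,1]$. Take a maximal $\rho$-separated subset of $E$. Among the measures on this finite set, maximise
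\[
\delta\,\nu(M)-\frac d{d+1}\sum_Q\frac{\nu(Q)^{1+1/d}}{l_Q}.
\]
The maximum is attained. At a maximiser, the function $\Pi(x)=\sum_{Q\ni x}\nu(Q)^{1/d}/l_Q$ is at least $\delta$ on the finite set, and equals $\delta$ on the support of $\nu$. Hence $\nu(Q)\le(\delta l_Q)^d$ for all $Q$, which gives \eqref{sparse}. Each $p\in E$ is within $\rho$ of a point where $\Pi\ge\delta$, which gives \eqref{gain}.

A ball of radius $r$ meets a bounded number of cubes of comparable side. Therefore
\[
\iint_\rho^1\nu(B(p,r))^{1/d}\frac{dr}{r^2}\,d\nu(p)\lesssim\int\Pi\,d\nu=\delta\,\nu(M)\lesssim1 .
\]
By lower semicontinuity, any weak limit $\nu_0$ as $\rho\to0$ has $\int\cW\nu_0\,d\nu_0<\infty$. It is carried by $\overline E$, so it vanishes by (C1). Thus $\nu(M)\to0$.

\step2 Spread each mass of the subfamily uniformly over $B(x_i,T\lambda_i)$, and call the result $\mu$. Then $w\asymp G\mu$. A ball of radius $r\le\rho$ meets a bounded number of these balls, and the $i$th contributes at most $C\lambda_i^d\min\{1,(r/T\lambda_i)^n\}$. Together with \eqref{sparse} this gives, for all $p$ and $r$,
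\begin{equation}\label{morrey}
\mu(B(p,r))\lesssim(r/T)^d,\qquad\int_0^\rho\Big(\frac{\mu(B(p,r))}{r^d}\Big)^{2/d}\frac{dr}r\lesssim T^{-2}.
\end{equation}
Let $\mu'\le\mu$, and let $\nu'\le\nu$ be obtained by moving the mass of $\mu'$ back to the centres. The scales $r\ge\rho$ contribute to the right side of (C3) for $\mu'$ at most a constant times
\[
\sum_Q\nu'(Q)^{1+2/d}\,l_Q^{-2}\le\int\Pi^2\,d\nu'=\delta^2\mu'(M).
\]
Consequently
\begin{equation}\label{testing}
\int(G\mu')^q\lesssim T^{-2}\mu'(M)\qquad\text{for all }\mu'\le\mu .
\end{equation}

\step3 We pass from \eqref{testing} to \eqref{MV} as in \cite{MV,KV}. Fix $p$. Put $B_j=B(p,r_j)$, starting from an index $j_0$ with $B_{j_0+1}=M$. Put $\Sigma_j=\sum_{j_0\le l\le j}\mu(B_l)r_l^{-2d}$. Then $\Sigma_\infty\asymp G\mu(p)$, and \eqref{morrey} gives $r_j^2\Sigma_j^{q-1}\lesssim T^{-2}$. In $B_{j+1}$ we have $G\mu\lesssim G(\mu|_{B_j})+\Sigma_j$. Hence \eqref{testing} yields
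\[
G\big((G\mu)^q\big)(p)\lesssim\sum_jr_j^{-2d}\int_{B_{j+1}}(G\mu)^q\lesssim T^{-2}\Sigma_\infty+\sum_jr_j^2\Sigma_j^q .
\]
Summing by parts, we bound the last sum by $C\sum r_j^2\Sigma_j^{q-1}(\Sigma_j-\Sigma_{j-1})\lesssim T^{-2}\Sigma_\infty$.
\end{proof}

The next two theorems concern $R=-1$ and hold for any sign of $Y(M,[g])$.

\begin{theorem}\label{lower}
There is a solution $u\ge0$ of $Lu=-u^q$ in $\Omega$ such that, for $p\in K$ and small $r$,
\[
u(x)\gtrsim r^{-2d}\,\cC(K\cap\overline B(p,r))\qquad\text{if }x\in\Omega,\ 2r\le|x-p|\le4r .
\]
\end{theorem}

\begin{proof}
Exhaust $\Omega$ by smooth open sets $\Omega_l\Subset\Omega_{l+1}$. By \cite{AM}, there is a positive solution $u_l$ in $\Omega_l$ which tends to infinity at the boundary. At a maximum of $u_{l+1}/u_l$ the equation gives $u_{l+1}\le u_l$. So the $u_l$ decrease to a solution $u\ge0$.

Let $B=B(p,10r)$, and take the measure $\mu$ from (C4) for $E=K\cap\overline B(p,r)$. Put
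\[
v=\eps\,G_B\mu-\eps^qG_B\big((G_B\mu)^q\big).
\]
Then $Lv\le-v_+^q$ in $B\setminus K$, and $v=0$ on $\partial B$. By comparison in $B\cap\Omega_l$, we get $v\le u$. For $x$ as in the statement, $G_B\mu(x)\asymp r^{-2d}\cC(E)$. Splitting the integral at distance $r/2$ from $x$, we find
\[
G_B\big((G_B\mu)^q\big)(x)\lesssim r^{-2d}\cC(E)+r^2\big(r^{-2d}\cC(E)\big)^q\lesssim r^{-2d}\cC(E).
\]
It remains to fix $\eps$ small.
\end{proof}

\begin{theorem}\label{upper}
Let $u>0$ solve $Lu=-u^q$ in $\Omega$, and let $p\in K$. Put $m_j=\cC(K\cap\overline B(p,2r_j))+r_j^{2d}$. Let $\varphi_j$ be given by (C5) for $E=K\cap S_j$ and $m=m_j$. Then for large $J$ the function
\[
f=u\prod_{j\ge J}(1-\varphi_j)^{2q'},
\]
extended by zero to $K$, satisfies \eqref{shell}.
\end{theorem}

\begin{proof}
{\bf 1.} Write $r=|x-p|$. Let $\chi_j$ be a standard cut-off, equal to $1$ for $r\le r_j$ and supported in $\{r<2r_j\}$. For $N\gg l>J+3$ put
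\[
\psi=\chi_J(1-\chi_N)\prod_{J\le j\le N}(1-\varphi_j),\qquad\eta=\psi^{2q'},\qquad
\mathcal D=|\nabla^2\psi|+|\nabla\psi|^2+|\nabla\psi|/r .
\]
The support of $\psi$ is compact in $\Omega$. Fix a small ball $B$ about $p$ and put $\Phi=G_B(r_l^{-n}1_{B(p,8r_l)})$. On the support of $\psi$ we have $\Phi\asymp(r+r_l)^{-2d}$ and $|\nabla\Phi|\lesssim\Phi/r$. Test the equation with $\eta\Phi$:
\[
\int u^q\eta\Phi+r_l^{-n}\int_{B(p,8r_l)}u\eta\lesssim\int u\,\psi^{2q'-2}\,\mathcal D\,\Phi .
\]
Since $(2q'-2)q=2q'$, Young's inequality lets us replace the right side by $C\int\mathcal D^{q'}\Phi$. The supports of the $\varphi_j$ have bounded overlap. So by (C5),
\[
\int\mathcal D^{q'}\Phi\lesssim A:=C_J+\sum_j\frac{m_j}{(r_j+r_l)^{2d}}+\frac{r_N^d}{r_l^{2d}} .
\]
Letting $N\to\infty$, we obtain \eqref{shell} for $n\ge4$, where $s=1$.

\step2 Let $n=3$, so that $s=2$, $q=5$, $q'=5/4$. Replace $u$ by $r_l^du(r_l\,\cdot)$. On the shell $S'=\{1/2<r<4\}$, step 1 bounds the integrals of $u\eta$, $u^q\eta$ and $\mathcal D^{q'}$ by $CA'$, where $A'=r_l^dA$. We have $L(u\eta)\le F_0+\operatorname{div}F_1$ with $|F_0|\lesssim u|\Delta\eta|$ and $|F_1|\lesssim u|\nabla\eta|$. The H\"older and Sobolev inequalities give, in $S'$,
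\[
\|F_0\|_{L^1}\lesssim A',\qquad\|F_1\|_{L^{3/2}}\lesssim\|u\psi^{3/2}\|_{L^5}\|\nabla\psi\|_{L^{15/7}}\lesssim(A')^{1/5+4/5}.
\]
Green's representation now bounds the $L^2$ norm of $u\eta$ on $\{1\le r\le2\}$ by $CA'$. This is \eqref{shell}.
\end{proof}

\section{Towers of bubbles}

In this section $Y(M,[g])>0$ and a point $x\in M$ is fixed.

\subsection{One bubble}

Let $k\in\{2,3,\dots,\infty\}$ be the supremum of the integers for which some metric conformal to $g$ has the form $\delta+O(|z|^k)$ in some coordinates $z$ centred at $x$. Fix such a metric and chart, of order $\min(k,n)$, with conformal factor $1$ at $x$. By conformal covariance we may work with this metric, and we write it as $g=\delta+h$.

If $k\le d$, let $H$ be the homogeneous part of $h$ of degree $k$. Then
\begin{equation}\label{nogauge}
H\ne\cL_X\delta+\psi\delta\quad\text{for all smooth }X,\psi\text{ on }\Rn .
\end{equation}
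Otherwise the Taylor coefficients of $X$ and $\psi$ would give a change of chart and of metric which increases $k$.

Let $\chi$ be a cut-off supported in the chart and equal to $1$ near $x$. Extend $r=|z|$ to a continuous function on $M$ comparable to the distance from $x$. Put $\bar k=\min(k,d)$ and
\[
(\gamma,\ \ell(\lambda))=
\begin{cases}
(k,\ \lambda^{2k})&\text{if }k<d,\\
(d,\ \lambda^{2d}\log(1/\lambda))&\text{if }k=d,\\
(d+1/4,\ \lambda^{2d})&\text{if }k>d .
\end{cases}
\]
In all cases $\gamma\le k$ and $\gamma<2d$.

We shall use the positive mass theorem in the following form \cite{SYmass}, \cite[Theorem 1.1]{KWW}. A complete scalar-flat manifold with one end, asymptotically flat of order greater than $d$, has positive ADM mass unless it is Euclidean space.

\begin{lemma}\label{bubble}
There is a polynomial $P$ of degree at most $2\bar k$ with the following properties. For $\alpha=(\lambda,y)$ with $|y|\le y_*$ and $\lambda$ small, there are $V_\alpha\in C^\infty(M)$ and $c_\alpha\in\mathbf R^{n+1}$, continuous in $\alpha$, such that, with $t=\lambda+r$,
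\begin{gather}
LV_\alpha=V_\alpha^q-c_\alpha\cdot\chi Y_\alpha,\qquad V_\alpha\asymp\lambda^dt^{-2d},\label{Veq}\\
|\nabla^j(V_\alpha-\chi U_\alpha)|\lesssim\lambda^dt^{\gamma-2d-j}\qquad(j\le3),\label{Vest}\\
c_\alpha=\ell(\lambda)\big[(2\bar kP(y),\nabla P(y))+o(1)\big]\qquad\text{as }\lambda\to0 .\label{force}
\end{gather}
If $k\le d$, then $P>0$. If $k\ge d$, then $P$ is constant. If $k>d$, then $P>0$ unless $M$ is conformally round.

If we use instead the original metric, its normal coordinates and $\gamma=1/4$, then \eqref{Veq}, \eqref{Vest} and $|c_\alpha|\lesssim\lambda^{1/2}$ hold uniformly in $x$.
\end{lemma}

\begin{proof}
{\bf 1.} We drop the index $\alpha$ and put $w_0=\lambda^dt^{-2d}$ and $V_0=G(\chi U^q)\asymp w_0$. Since $L(\chi U)-\chi U^q=O(w_0t^{\gamma-2})$, estimate \eqref{power} gives $V_0-\chi U=O(w_0t^\gamma)$. We seek $V=V_0+Gf$, using the norm $\|f\|=\sup|f|/(w_0^qt^\gamma)$. The equation is
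\[
f-qV_0^{q-1}Gf+c\cdot\chi Y=(V_0^q-\chi U^q)+\big[(V_0+Gf)^q-V_0^q-qV_0^{q-1}Gf\big].
\]
We supplement it by $\int_DfZ\,dz=0$, where $D=\{r\le T\lambda\}$.

By \eqref{power}, $|Gf|\lesssim\|f\|(\lambda/t)^{1/8}w_0t^\gamma$ and $G(1_{M\setminus D}|f|)\lesssim T^{-2}\|f\|w_0t^\gamma$. Fix $T$ large and then take $\lambda$ small. After dilation by $\lambda$, the left side is close in norm to the operator which equals that of Lemma~\ref{linear} (second case) in $D$ and the identity outside. So it has a uniformly bounded inverse, with $c$ measured in units of $\lambda^\gamma$.

The first term on the right has bounded norm. Since $|Gf|\lesssim\lambda^{1/4}\|f\|w_0$, the bracket has Lipschitz constant $O(\lambda^{1/4})$ on bounded sets. The contraction principle gives $V=(1+o(1))V_0$ and $c=O(\lambda^\gamma)$, both continuous in $\alpha$. Scaled Schauder estimates give \eqref{Vest}.

\step2 Put $w=V-U$ near $x$, and $\cN(h,u)=\sqrt{\det g}\,(L_gu-u^q)$. Let $\cN_1$ and $\cN_2$ be the linear and quadratic parts of $\cN(h,U+w)$ in $(h,w)$. By \eqref{Vest}, near $x$,
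\[
\cN_2=O(t^{2\gamma-2}U),\qquad\cN-\cN_1-\cN_2=O(t^{3\gamma-2}U).
\]
The expression $\cN$ is the Euler--Lagrange operator, with respect to $u$, of
\begin{equation}\label{EH}
\int\Big(\frac{uL_gu}2-\frac{u^{q+1}}{q+1}\Big)dv_g=\int\Big(\frac{R(\tilde g)}{8n(n-1)}-\frac1{q+1}\Big)dv_{\tilde g},\qquad\tilde g=u^{2/d}g .
\end{equation}
For every $\alpha$, the round metric $U_\alpha^{2/d}\delta$ is critical for the right side among {\it all} metrics. Differentiating this fact in $\alpha$, we get $\int\cN_1(h',w')Z=0$ for compactly supported $(h',w')$.

Let $\chi_1$ be a cut-off at a small radius $r_*$. Test \eqref{Veq} with $\chi_1Z$. We obtain $-a(\mathrm{Id}+o(1))c=I_1+I_2$, where
\[
I_1=\int\chi_1(\cN-\cN_1)Z,\qquad I_2=\int\big(\chi_1\cN_1(h,w)-\cN_1(\chi_1h,\chi_1w)\big)Z .
\]
The second integrand is supported where $r\asymp r_*$. Hence
\begin{equation}\label{I12}
|I_1|\lesssim\lambda^{2d}\int_\lambda^{3r_*}t^{2\gamma-2d}\,\frac{dt}t,\qquad|I_2|\le C(r_*)\lambda^{2d}.
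\end{equation}
For $\gamma<d$ this gives $c=O(\lambda^{2\gamma})$. In particular the last assertion of the lemma follows.

\step3 Let $k<d$. Along subsequences, $y$ converges, $\lambda^{-k}h(\lambda\,\cdot)\to H$, and $\lambda^{d-k}w(\lambda\,\cdot)\to w_H$ locally in $C^2$. The limit satisfies
\begin{equation}\label{corrector}
\cN_1(H,w_H)=0,\qquad|\nabla^jw_H|\lesssim(1+|z|)^{k-2d-j}.
\end{equation}
By dominated convergence, $-a\lambda^{-2k}c\to\int\cN_2(H,w_H)Z$, where the bubble is now $U_{(1,y)}$.

Let $\mathcal Q_\alpha(H,w)$ be the integral of the quadratic part of the density in \eqref{EH}. Since $k<d$, it converges absolutely for pairs with the growth in \eqref{corrector}. So identities for compactly supported pairs extend to them by cut-off. Expanding the $\alpha$-derivative of \eqref{EH} to second order gives $(\partial_\alpha\mathcal Q_\alpha)(H,w)=\int\cN_2(H,w)Z_\alpha$. The derivative of $\mathcal Q_\alpha$ in $w$ is $\cN_1$.

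By the Fredholm alternative in the proof of Lemma~\ref{linear} and by step 2, problem \eqref{corrector} is solvable for every polynomial tensor of degree at most $k$ in place of $H$. The solution is unique modulo $Z$ and can be chosen linear in the tensor. Using translations and dilations, we can thus include $w_H$ in a smooth family $w_\alpha$ of solutions. The critical value has the form
\[
\mathcal Q_{(\mu,y)}(H,w_{(\mu,y)})=-a\mu^{2k}P(y),
\]
where $P(y)$ is a fixed quadratic form evaluated at the polynomial $H(y+\cdot)$. Differentiating in $(\mu,y)$, we obtain \eqref{force}.

To see that $P>0$, regard the first order variation of $\tilde g$ as a tensor on the round sphere. It belongs to $H^1$, because $k<d$. Decompose it into a transverse traceless part $h_{TT}$, a Lie derivative of the round metric, and a conformal part. The Hessian of \eqref{EH} annihilates Lie derivatives, and makes the other two parts orthogonal. On $h_{TT}$ it is a negative multiple of $\int(|\nabla h_{TT}|^2+2|h_{TT}|^2)$, computed on the unit sphere \cite[4.60]{Besse}. By \eqref{corrector}, the conformal part contributes zero. So $P(y)>0$ unless $h_{TT}=0$. In that case $H=\cL_X\delta+\psi\delta$, and $X$ is smooth in $\Rn$ by elliptic regularity. This contradicts \eqref{nogauge}.

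\step4 Let $k\ge d$. Where $r\gg\lambda$ we have $U\sim\lambda^dU_\infty$ with $U_\infty=|z|^{-2d}$. There also $Z/U\to(d,0)$, and the power term in $\cN$ is negligible. Let $\cN^\infty$ denote $\cN$ without that term, expanded at $U_\infty$.

In the coordinates $\hat z=z/|z|^2$, the metric $\hat g=(U_\infty+w)^{2/d}(\delta+h)$ equals $\delta+\hat h$ up to quadratic terms. Here $\hat h$ depends linearly and pointwise on $(h,w)$. We have
\begin{equation}\label{invert}
4n(n-1)\,(U_\infty+w)\,\cN^\infty(h,U_\infty+w)\,dz=R(\hat g)\,dv_{\hat g}.
\end{equation}
The linear part of the right side is $R_1(\hat h)\,d\hat z$, where $R_1(\hat h)=\partial_a\partial_b\hat h_{ab}-\Delta\operatorname{tr}\hat h$.

Suppose that $k>d$. Away from $x$, $\lambda^{-d}V$ converges to $\Gamma=aG(\cdot,x)$. The metric $\hat g=\Gamma^{2/d}g$ is scalar-flat, and by \eqref{Vest} it is asymptotically flat of order $\gamma>d$. By \eqref{invert}, the last $n$ components of $\lambda^{-2d}I_2$ tend to zero. The first tends to a positive dimensional multiple of
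\[
\int\big(\chi_1R_1(\hat h)-R_1(\chi_1\hat h)\big)\,d\hat z,
\]
taken over the annulus where $\chi_1$ varies. Now let $r_*\to0$. The first term disappears, since $R_1(\hat h)=O(|\hat z|^{-2\gamma-2})$. By the divergence theorem, the second tends to minus the ADM flux. By \eqref{I12}, $\lambda^{-2d}I_1=O(r_*^{1/2})$. So \eqref{force} holds with $P$ a positive multiple of the mass of $\hat g$. If $\hat g$ is Euclidean, then $M$ is conformally round \cite{LP}. Otherwise $P>0$.

Suppose that $k=d$, so that $d\ge2$. Dilate by a radius $\rho$ with $\rho\to0$ and $\rho/\lambda\to\infty$. Then $\rho^{-d}h(\rho\,\cdot)\to H$, and along subsequences $(\rho/\lambda)^dw(\rho\,\cdot)\to w_\infty$. The limit satisfies $\cN_1^\infty(H,w_\infty)=0$ and $|w_\infty|\lesssim|z|^{-d}$. No nonzero harmonic function in $\Rn\setminus\{0\}$ obeys this bound. So $w_\infty$ is unique and homogeneous. Integrating over spheres, we get
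\[
I_1=\lambda^{2d}\log(1/\lambda)\,[(d\,\Xi,0)+o(1)],\qquad\Xi=\int_{|z|=1}\cN_2^\infty(H,w_\infty)\,U_\infty .
\]
The corresponding $\hat h$ is homogeneous of degree $-d$, and $R_1(\hat h)=0$. Write $\hat h=\hat h_{TT}+\cL_X\delta+\psi\delta$ with homogeneous terms. Here $X$ is found by convolution with the fundamental solution of the conformal vector Laplacian, which converges because $2<d+1<n$. The equation $R_1(\hat h)=0$ makes $\psi$ harmonic, so $\psi=0$.

Modulo divergences, the quadratic part of $R\,dv$ is unchanged by $\cL_X\delta$ and equals $-\frac14|\nabla\hat h_{TT}|^2$. The divergence of a field homogeneous of degree $1-n$ has zero mean on spheres. So by \eqref{invert}, $\Xi$ is a negative multiple of $\int_{|\hat z|=1}|\nabla\hat h_{TT}|^2$. If $\hat h_{TT}=0$, then $H=\cL_{X'}\delta+\psi'\delta$ with $X'$ homogeneous of degree $k+1$. Such an $X'$ is smooth by elliptic regularity, contrary to \eqref{nogauge}. Hence $\Xi<0$, and \eqref{force} holds with a constant $P>0$.
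\end{proof}

\subsection{One end}

We now stack infinitely many bubbles at $x$. The resulting end must tolerate a nearly constant background $\beta$ and a small source $\zeta$, both unknown in advance. So we state the result as a fixed point problem. In the statement, $g$ is the original metric and $r=|\cdot-x|$.

\begin{theorem}\label{tower}
There is $C_x\ge1$, and for every $T\ge C_x$ there is $\eps(x,T)>0$, with the following property. Let $\lambda\le\eps(x,T)$ and $B=B(x,2T\lambda)$. Let $I\subset[\lambda^{1/8},\,\eps(x,T)\lambda^{-d}]$ be a compact interval. Then there are $\zeta_0>0$, a compact convex metrisable subset $X$ of a locally convex space, and continuous maps
\[
(\xi,b)\mapsto v\in C^1_{loc}(M\setminus\{x\}),\qquad(\xi,b,\vartheta,\zeta)\mapsto\mathcal T\in X .
\]
They are defined for $\xi\in X$, $b\in I$, $\vartheta\in C(\overline B)$ with $|\vartheta-1|\le1/C_x$, and measurable $\zeta$ with $|\zeta|\le\zeta_0r^{-2}$. The topology on $\zeta$ is convergence in measure. For all $(\xi,b)$,
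\begin{equation}\label{vbounds}
\frac{\lambda^d}{C_x(\lambda+r)^{2d}}\le v\le C_x\min\Big\{\frac1{r^d},\frac{\lambda^d}{r^{2d}}\Big\},\qquad|\nabla v|\le\frac{C_xv}r .
\end{equation}
Also $r^dv\ge c>0$ for $r\le\lambda$, with $c$ independent of $(\xi,b)$. If $\mathcal T(\xi,b,\vartheta,\zeta)=\xi$, then
\begin{equation}\label{towereq}
Lv=(v+\beta)^q-\beta^q+\zeta\quad\text{in }M\setminus\{x\},\qquad\text{where }\beta=b\,\vartheta\,1_B .
\end{equation}
In addition:

(A) if $\min I\ge\lambda^{1/4-d}$, then $C_x$ and $\eps(x,T)$ can be taken independent of $x$;

(B) if $M$ is not conformally round, then $I=\{0\}$ is also allowed.
\end{theorem}

\begin{proof}
We pass to the metric, chart and function $r$ of Lemma~\ref{bubble}, using its uniform version in case (A). This changes $\vartheta$ by a factor $1+o(1)$.

The constants are chosen in the order $y_*$, $\Lambda$, $A$, $\sigma$, $T$, $\eps(x,T)$, $\zeta_0$. Here $\sigma$ is a small bound for $|\vartheta-1|$. Implicit constants may depend on the chart, $y_*$ and $\Lambda$, but not on $\sigma$ or $T$. The symbol $o(1)$ refers to $\eps(x,T)\to0$ with $T$ fixed.

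\step1 In case (A), and also when $k\ge d$ and $b\ge\lambda^{1/8}$, we have $c_{(\lambda,y)}=o(b\lambda^d)$. In these cases redefine $\ell=0$ and $P=1$. In the remaining cases $P>0$ by Lemma~\ref{bubble}. Put
\[
e_0=b\lambda^d,\qquad\ell=\ell(\lambda),\qquad\eps^2=e_0+\ell=o(1).
\]
Then $c_{(\lambda,y)}=\ell\,(2\bar kP,\nabla P)+o(\eps^2)$. Also $c_{(\lambda',y)}=o(\eps^2)$ when $\lambda'/\lambda\to0$.

We claim that the set of $y$ such that
\begin{equation}\label{badset}
\nabla P(y)=\mu y\quad\text{for some }\mu\ge\frac{4\bar kP(y)}{1+|y|^2}
\end{equation}
is bounded. It is semialgebraic. If it were unbounded, it would contain a $C^1$ curve $y(t)$, $t\ge t_0$, with $|y(t)|=t$ \cite[Chapter 2]{BCR}. Along this curve $\frac d{dt}P=\mu t\ge4\bar ktP/(1+t^2)$. So $P\gtrsim t^{4\bar k}$, which contradicts $\deg P\le2\bar k$.

Fix $y_*\ge1$ such that \eqref{badset} fails for $|y|=y_*$. Then fix $\Lambda$ such that
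\begin{equation}\label{Lambda}
4\eps^2/\Lambda\le e_0+2\bar k\ell P(y)/d\le\Lambda\eps^2/4\qquad\text{for }|y|\le y_* .
\end{equation}

\step2 The parameters of the tower are $e_j/\eps^2\in[1/\Lambda,\Lambda]$ and $|y_j|\le y_*$, for $j\ge1$. Define $\alpha_j=(\lambda_j,y_j)$ by
\[
\lambda_1=\lambda,\qquad U_{\alpha_j}(0)\,\lambda_{j+1}^d=e_j .
\]
Then $(\lambda_{j+1}/\lambda_j)^d\asymp\eps^2$. We abbreviate the index $\alpha_j$ to $j$ in $U$, $V$, $Y$, $Z$, $\cK$. Put
\[
W=\sum_jV_j,\qquad\tau=\min_j|\log(r/\lambda_j)|,
\]
\[
\omega=r^{-d}\min\{e^{-d\tau},\eps^2e^{d\tau}\},\qquad\Theta=r^{-2}e^{-2\tau}\omega .
\]
The $j$th {\it cell} is the set where the minimum defining $\tau$ is attained at $j$. It contains the {\it core} $D_j=\{\lambda_j/T\le r\le T\lambda_j\}$. We have
\[
W\asymp r^{-d}e^{-d\tau},\qquad\Theta\asymp W^{q-1}\omega,\qquad\eps^2W+\beta\lesssim\omega\lesssim W .
\]
In the $j$th cell, $W-V_j\lesssim\omega$. In $D_j$, $\omega\asymp\eps^2\lambda_j^{-d}(1+(\lambda_j/r)^{2d})$, which is $o(W)$.

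We claim that
\begin{equation}\label{weights}
\begin{gathered}
G\Theta\lesssim\omega\ \text{ in }M,\qquad G\Theta\lesssim T^{-1/2}\omega\ \text{ outside the cores},\\
G(1_{M\setminus D_j}\Theta)\lesssim T^{-1/2}\omega\ \text{ in }D_j .
\end{gathered}
\end{equation}
Indeed, put $t=\log r$. For a function $f\ge0$ of $r$,
\[
(r^dGf)(t)\lesssim\int e^{-d|t-t'|}(r^{d+2}f)(t')\,dt' .
\]
The function $\log(r^d\omega)$ is $d$-Lipschitz in $t$. So for $S\ge0$, each cell contributes at most $Ce^{-2S}\omega$ to $G(1_{\{\tau\ge S\}}\Theta)$. Further, $\eps^2e^{-d\tau}\le r^d\omega\le\eps$. Hence a cell whose index differs by $i\ge3$ from that of the point contributes at most $C\eps(C\eps^2)^{i-3}e^{-2S}\omega$. Thus
\[
G(1_{\{\tau\ge S\}}\Theta)\lesssim e^{-2S}\omega .
\]
Direct integration shows that the part $\{\tau\le S\}$ of the $j$th cell contributes at most $C\eps^2e^{2dS}V_j$ to $G\Theta$.

The choice $S=0$ gives the first bound in \eqref{weights}. The choice $S=\frac12\log T$ gives the second, because $\eps^2W\lesssim(\eps^2+T^{-2d})\omega$ outside the cores. The choice $S=\log T$ gives the third.

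\step3 A point $\xi\in X$ consists of the parameters $(e_j/\eps^2,y_j)_{j\ge1}$ and a function $\mathsf f$ in the unit ball of $L^\infty(M)$. The topology is the product topology, with the weak-$*$ topology on $\mathsf f$. Put
\[
f=A\,\Theta\,\mathsf f,\qquad v=W+Gf .
\]
We require $AT^{-1/2}\le\sigma$. By \eqref{weights}, $|Gf|\lesssim\sigma W$, so $v\asymp W$. Also $|Lv|\lesssim r^{-2}W$. This gives \eqref{vbounds}, and $r^dv\gtrsim\eps$ for $r\le\lambda$. Since $\Theta\lesssim r^{-d-2}$ is integrable, $v$ depends continuously on $(\xi,b)$.

Choose $\zeta_0$ so small that $\zeta_0r^{-2}\le\sigma\Theta$ and $\zeta_0\le\sigma\eps^2$ for all $b\in I$. Equation \eqref{towereq} is equivalent to $f=\mathcal E$, where
\[
\mathcal E=(v+\beta)^q-\beta^q+\zeta-\sum_jV_j^q+\sum_jc_{\alpha_j}\cdot\chi Y_j .
\]
Outside the cores, $|\mathcal E|\lesssim\Theta$ by step 2. In $D_j$ put $F_j=\mathcal E-\cK_j(1_{D_j}f)$. There $V_j=(1+o(1))U_j$, and $v+\beta-V_j=o(V_j)$. Moreover,
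\[
W-V_j+\beta=e_{j-1}\lambda_j^{-d}+\lambda_{j+1}^d|z|^{-2d}+O(\sigma)\omega,\qquad Gf=G_0(1_{D_j}f)+O(\sigma)\omega .
\]
The first relation follows from \eqref{Vest}, and the second from \eqref{weights}. Therefore
\begin{equation}\label{Fj}
F_j=qU_j^{q-1}\big(e_{j-1}\lambda_j^{-d}+\lambda_{j+1}^d|z|^{-2d}\big)+c_{\alpha_j}\cdot Y_j+O(\sigma)\Theta .
\end{equation}

Define $\tilde f=\mathcal E$ outside the cores. In $D_j$ let $(\tilde f,c_j)$ be the solution with datum $F_j$ from Lemma~\ref{linear} (first case), dilated by $\lambda_j$. Then $|\tilde f|\le C\Theta$, with $C$ independent of $A$ and $T$. We fix $A=C$.

Next, $\int U_\alpha^q=a\lambda^d$ and $\int U_\alpha^q|z|^{-2d}=aU_\alpha(0)$. Differentiate these identities in $\alpha$, and use \eqref{Fj} and the last formula of Lemma~\ref{linear}. For large $T$ we find that $c_j=(c_j^0,c_j')$ satisfies
\begin{equation}\label{cj}
\begin{aligned}
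c_j^0&=2\bar k\ell P(y_1)\,1_{\{j=1\}}+d\,(e_{j-1}-e_j)+O(\sigma\eps^2),\\
c_j'&=\ell\,\nabla P(y_1)\,1_{\{j=1\}}-\frac{2d\,e_j\,y_j}{1+|y_j|^2}+O(\sigma\eps^2).
\end{aligned}
\end{equation}

The map $\mathcal T$ replaces $\mathsf f$ by $\tilde f/(A\Theta)$. It replaces $e_j/\eps^2$ and $y_j$ by the points of $[1/\Lambda,\Lambda]$ and $\{|y|\le y_*\}$ nearest to
\[
(e_j+c_j^0)/\eps^2\qquad\text{and}\qquad y_j+c_j'/\eps^2 .
\]
When the arguments converge, $\mathcal E$ and $F_j$ converge in measure and locally boundedly. The operators in Lemma~\ref{linear} are compact and the solution is unique. Hence $\tilde f$ converges in measure, $c_j$ converges, and $\mathcal T$ is continuous.

\step4 At a fixed point,
\[
Lv=(v+\beta)^q-\beta^q+\zeta-\sum_j1_{D_j}\,c_j\cdot Y_j .
\]
Moreover, $c_j^0=0$ unless $e_j/\eps^2$ is an endpoint of its interval and $c_j^0$ points outwards. Similarly, $c_j'=0$ unless $|y_j|=y_*$ and $c_j'=\mu y_j$ with $\mu>0$. We prove by induction that all $c_j$ vanish when $\sigma$ is small.

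By \eqref{Lambda} and \eqref{cj}, $c_1^0$ points inwards at both endpoints. So $c_1^0=0$. Then $e_1/\eps^2\in[3/\Lambda,\Lambda/3]$, and
\[
c_1'=\ell\,\nabla P(y_1)-\frac{2y_1}{1+|y_1|^2}\big(2\bar k\ell P(y_1)+d\,e_0\big)+O(\sigma\eps^2).
\]
For $|y_1|=y_*$, the main term does not lie on the ray $\{\mu y_1\colon\mu\ge0\}$, because \eqref{badset} fails. By compactness in $(\ell/\eps^2,y_1)$, its distance from the ray is $\gtrsim\eps^2$. Hence $c_1'=0$.

Suppose that $c_1=\dots=c_{j-1}=0$. We claim that
\begin{equation}\label{nodrift}
|e_{j-1}-e_1|\lesssim\sigma\eps^2,\qquad\text{uniformly in }j .
\end{equation}
Given this, \eqref{cj} shows that $c_j^0$ and $c_j'$ point strictly inwards at the boundaries. Then $c_j=0$, and the induction is complete.

For $j\le n+1$, \eqref{nodrift} follows by adding the relations \eqref{cj}. For larger $j$ we use the Euclidean Pohozaev integral
\[
\mathcal P(\rho)=\int_{|z|=\rho}\Big(\rho v_r^2-\frac\rho2|\nabla v|^2+d\,vv_r+\frac{n(n-2)}{q+1}\rho\,v^{q+1}\Big).
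\]
Near the neck $\rho_i=(\lambda_{i-1}\lambda_i)^{1/2}$ we have $v=U_{i-1}(0)+\lambda_i^d|z|^{-2d}+O(\sigma\eps r^{-d})$. The gradient of the error is $O(\sigma\eps r^{-d-1})$, by \eqref{Vest}, \eqref{weights} and interior estimates. Therefore
\[
\mathcal P(\rho_i)=-2d^2|\mathbf S^{n-1}|\,e_{i-1}+O(\sigma\eps^2).
\]
For $\rho_j\le r\le\rho_{n+1}$ equation \eqref{towereq} holds. So in that region
\[
|L_0v-v^q|\lesssim r|\nabla^2v|+|\nabla v|+v+(b+\zeta_0)r^{-2}.
\]
We have $v+r|\nabla v|\lesssim r^{-d}$. The mean of $|\nabla^2v|$ over dyadic shells is $O(r^{-d-2})$. Multiplying by $z\cdot\nabla v+d\,v$ and integrating, we get
\[
|\mathcal P(\rho_j)-\mathcal P(\rho_{n+1})|\lesssim\rho_{n+1}+(b+\zeta_0)\rho_{n+1}^d .
\]
Since $\rho_{n+1}\asymp\lambda\eps^{(2n-1)/d}$ and $b\lambda^d\le\eps^2$, the right side is $o(\eps^2)$. This proves \eqref{nodrift} and the theorem.
\end{proof}

\section{Proof of the capacitary tests}

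\subsection{Sufficiency}

{\bf Negative curvature.} Assume \eqref{wiener}, and take $u$ from Theorem~\ref{lower}. Every component of $\Omega$ has a boundary point in $K$, near which the lower bound is positive. So $u>0$ by the strong maximum principle. The same bound and \eqref{wiener} give \eqref{complete}.

\medskip\noindent
{\bf Zero curvature.} Assume \eqref{polar}. Apply Theorem~\ref{equil} with $E=K$, $T=1$, $\delta=1/10$ to obtain measures $\nu_s$ with $\nu_s(M)\le2^{-s}$. Put $u=G(\sum\nu_s)$. Then $Lu=0$ in $\Omega$, and $u\gtrsim r^{-2d}\nu_s(B(p,r))$ in $\overline B(p,r)$. For any $r_*>0$, the range $r\ge r_*$ contributes $o(1)$ to \eqref{gain} as $s\to\infty$. So the integral in \eqref{complete} over $(0,r_*)$ has a positive lower bound independent of $r_*$. Hence it diverges.

\medskip\noindent
{\bf Positive curvature.} Assume \eqref{polar} and exclude the once punctured sphere. Note that $K$ has measure zero, by (C1). For a centre $x_i$ we write $\varrho_i=|\cdot-x_i|$.

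\step1 We first describe one generation of ends. Suppose that we are given a finite set $F'\subset K$ and a compact family of continuous functions $u'$ on $M\setminus F'$ with
\[
0<b_0\le u'\le C'\sum_{x_i\in F'}\varrho_i^{-d}.
\]
Fix an integer $m$. In steps 1 and 2 the implicit constants depend only on $m$ and $(M,g)$. We shall choose a small $\sigma\le1/(2m)$ and then a large $T=T_m\ge m$, both depending only on $m$ and $(M,g)$.

Let $E\subset K$ be a nonempty set at positive distance from $F'$, on which $C_x\le m$ and $\eps(x,T_m)\ge\eps_0>0$. Let $0<\kappa\le b_0$. We choose, in this order, a small $\delta=\delta(m,\eps_0)$, a small neighbourhood $N$ of $\overline E$, and a small $\rho$. The symbol $o(1)$ refers to $\rho\to0$. Let $\bar u$ bound all the $u'$ in a fixed neighbourhood of $\overline E$ containing $N$.

Take $x_i$, $\lambda_i$, $w_i$ from Theorem~\ref{equil}, and put $w=\sum w_i$. The balls $B_i=B(x_i,2T\lambda_i)$ are disjoint and lie in $N$. Let $v_i=v_i(\xi_i,b_i)$ be given by Theorem~\ref{tower} at $x_i$, with $I_i=[b_0/2,\eps_0\lambda_i^{-d}]$. By \eqref{vbounds}, $v_i\ge w_i/m$ everywhere, and $v_i\lesssim w_i$ outside $B_i$. Put
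\[
\omega_*=\min\Big\{w+\kappa,\ \min_i\big(w-w_i+u'(x_i)\big)\Big\},\qquad\psi=\sigma\,\omega_*\,\mathsf a,
\]
\[
u''=u'+\psi+\sum_iv_i .
\]
Here $\mathsf a$ is a further unknown. It ranges over the compact convex set $\mathcal A\subset C(M)$ of functions with $|\mathsf a|\le1$ and with Lipschitz constant at most a number fixed below. We have
\begin{equation}\label{monotone}
u''-u'\ge\frac12\sum_iv_i-\kappa .
\end{equation}

Put $\beta_i=u''-v_i$ in $\overline B_i$. By \eqref{sparse}, $(w-w_i)(x_i)\lesssim(\delta/\rho)^d$. Hence
\[
\frac{b_0}2\le\beta_i(x_i)\asymp(w-w_i+u')(x_i)\lesssim(\delta/\rho)^d+\bar u .
\]
Since $\lambda_i\le\delta\rho$, we get $\beta_i(x_i)\in I_i$. Put $\vartheta_i=\beta_i/\beta_i(x_i)$. The gradient bound in \eqref{vbounds}, the bound on $\psi$, and the equicontinuity of the $u'$ give
\[
|\vartheta_i-1|\le C(\sigma+T\delta)+o(1)\le1/m .
\]
This fixes $\sigma$.

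\step2 Put $\tilde v_i=1_{M\setminus B_i}v_i$ and
\[
\cS=\Big(u'+\psi+\sum_i\tilde v_i\Big)^q-(u')^q-\sum_i\tilde v_i^q .
\]
Extend $\beta_i$ by zero. Checking separately inside and outside the balls, we find
\begin{equation}\label{identity}
\cS+\sum_i\big[(v_i+\beta_i)^q-\beta_i^q\big]=(u'')^q-(u')^q .
\end{equation}
We claim that
\begin{equation}\label{outer}
|G(1_N\cS)|\le\sigma\omega_* .
\end{equation}
In $N$ we have $|\cS|\lesssim w^q+\bar u^q$. For each $i$ we also have there
\[
|\cS|\lesssim(w-w_i)^q+\bar u^q+w_i^{q-1}\big(w-w_i+u'(x_i)+u'\big).
\]
Now $G(w_i^{q-1})\lesssim T^{-2}$. So \eqref{3G} gives $G(w_i^{q-1}(w-w_i))\lesssim T^{-2}(w-w_i)$. By equicontinuity, $G(1_Nw_i^{q-1}u')\lesssim T^{-2}u'(x_i)+o(1)$. Together with \eqref{MV}, this yields
\begin{align*}
G(1_N|\cS|)&\lesssim T^{-2}w+\bar u^q\,G1_N,\\
G(1_N|\cS|)&\lesssim T^{-2}\big(w-w_i+u'(x_i)\big)+\bar u^q\,G1_N+o(1).
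\end{align*}
Fix $T=T_m$ with $CT^{-2}\le\sigma/4$. Since $\overline E$ has measure zero, we can choose $N$ with $C\bar u^qG1_N\le\sigma\kappa/4$. Then \eqref{outer} holds for small $\rho$.

The functions $1_N\cS$ are bounded independently of the Lipschitz constant of $\mathsf a$. The functions $\omega_*$ are uniformly Lipschitz and bounded below. So we can fix the Lipschitz constant in the definition of $\mathcal A$ so that $G(1_N\cS)/(\sigma\omega_*)\in\mathcal A$ always.

Finally, the total mass $\sum\lambda_i^d$ is $o(1)$. So $w\le\kappa$ outside $N$ for small $\rho$. Hence
\begin{equation}\label{leak}
|u''-u'|\lesssim\kappa,\qquad|\cS|\lesssim\kappa\,(u')^{q-1}\le C''\kappa\sum_{x_i\in F'}\varrho_i^{-2}\qquad\text{outside }N,
\end{equation}
where $C''$ does not depend on $\kappa$, $N$ or $\rho$.

\step3 We construct the first generation $u_1$, with set of centres $F_1$.

Suppose that $K$ is infinite, or that $M$ is the round sphere. Then $K$ contains two points at an arbitrarily small distance $\rho$; on the sphere we first apply a M\"obius map. Take these two centres, with $\lambda_1=\lambda_2=\delta\rho$. Then \eqref{sparse} and \eqref{MV} are immediate. Repeat steps 1 and 2 with $u'=\bar u=\kappa=0$ and $N=M$. Use case (A) of Theorem~\ref{tower}, with $I_i=[\lambda_i^{1/4-d},\eps_0\lambda_i^{-d}]$. This is legitimate for small $\rho$, because now $\beta_i(x_i)\asymp(\delta/\rho)^d$.

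Otherwise $M$ is not conformally round. Take one point $x_1\in K$ and let $u_1=v_1$ be given by case (B). Here $\beta_1=\psi=\cS=0$, $\vartheta_1=1$ and $N=M$.

In both cases $u_1\ge\frac12\sum_{F_1}v_i$. Fix $b_0>0$ such that $\sum_{F_1}v_i\ge4b_0$ for all values of the unknowns.

\step4 The set $K$ is the union of the countably many pieces
\[
K_{m,l}=\{x\in K\colon C_x\le m,\ \eps(x,T_m)\ge1/l\}.
\]
List the pieces in a sequence, indexed by $s\ge2$, in which each occurs infinitely often. Suppose that $u_{s-1}$ has been constructed, and let $F_{<s}$ be the set of its centres. Since $v_i\ge c_i\varrho_i^{-d}$ near $x_i$, there is $t_s>0$ such that
\begin{equation}\label{oldgain}
\int_{t_s}^{1/s}\inf_{\overline B(p,r)}v_i^{1/d}\,dr\ge1\qquad\text{whenever }x_i\in F_{<s},\ |p-x_i|\le t_s .
\end{equation}
This holds for all values of the unknowns. Let $E_s$ be the $s$th piece with the balls $\overline B(x_i,t_s)$, $x_i\in F_{<s}$, removed. If $E_s$ is empty, put $u_s=u_{s-1}$ and $\cS_s=0$.

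Otherwise apply steps 1 and 2 to $u'=u_{s-1}$ and $E=E_s$. We obtain $u_s=u''$, new centres $F_s$, a measure $\nu_s$, and $N_s$, $\cS_s$, $\psi_s$. We take $N_s$ within distance $1/s$ of $K$. By \eqref{leak}, we can take $\kappa=\kappa_s\le2^{-s}b_0$ so small that outside $N_s$
\begin{equation}\label{small}
|u_s-u_{s-1}|\le2^{-s},\qquad|\cS_s|\le2^{-s}\min\Big\{\frac1{\#F_{<s}},\ \min_{F_{<s}}\zeta_{0,i}\Big\}\sum_{F_{<s}}\varrho_i^{-2}.
\end{equation}
Here $\zeta_{0,i}$ is the number $\zeta_0$ of Theorem~\ref{tower} for the centre $x_i$. We also take $\rho=\rho_s$ so small that the range $r\ge1/s$ contributes at most half of the lower bound in \eqref{gain}. By \eqref{monotone},
\begin{equation}\label{ulower}
u_s\ge\frac12\sum_{F_{<s+1}}v_i-b_0\ge\frac14\sum_{F_{<s+1}}v_i\ge b_0 .
\end{equation}
The upper bound required in step 1 follows from \eqref{vbounds}. So the induction continues.

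\step5 The errors left outside the sets $N_s$ are handed to the older ends. For $x_i\in F_t$ put
\[
\zeta_i=\sum_{s>t}1_{M\setminus N_s}\,\cS_s\,\frac{\varrho_i^{-2}}{\sum_{F_{<s}}\varrho_j^{-2}} .
\]
By \eqref{small}, $|\zeta_i|\le\zeta_{0,i}\varrho_i^{-2}$, and $\zeta_i$ depends continuously on the unknowns.

Consider the product of all the sets $X_i$, $I_i$ and $\mathcal A_s$. It is compact and convex. Define a continuous map of this product into itself by
\[
\xi_i\mapsto\mathcal T_i(\xi_i,b_i,\vartheta_i,\zeta_i),\qquad b_i\mapsto\beta_i(x_i),\qquad
\mathsf a_s\mapsto\frac{G(1_{N_s}\cS_s)}{\sigma\omega_*},
\]
where $\sigma$ and $\omega_*$ are those of the $s$th generation. By the Schauder--Tychonoff theorem it has a fixed point.

At the fixed point, $L\psi_s=1_{N_s}\cS_s$, and $v_i$ solves \eqref{towereq} with $\beta=\beta_i$ and $\zeta=\zeta_i$. Summing \eqref{identity} over the generations, we get in $\Omega$
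\[
Lu_s-u_s^q=\sum_{F_{<s+1}}\zeta_i-\sum_{t\le s}1_{M\setminus N_t}\cS_t .
\]
The terms with $t\le s$ cancel against the corresponding terms of the $\zeta_i$. So \eqref{small} gives
\[
|Lu_s-u_s^q|\le\sum_{t>s}1_{M\setminus N_t}|\cS_t|\le2^{-s}\operatorname{dist}(\cdot,K)^{-2}.
\]
Again by \eqref{small}, $u_s$ converges locally uniformly in $\Omega$. The limit $u\ge b_0$ solves $Lu=u^q$, and it is smooth by elliptic regularity.

\step6 It remains to check \eqref{complete}. By \eqref{ulower}, $u\ge\frac14\sum v_i$, the sum being over all centres. Let $p\in K_{m,l}$, and let $s$ be one of the infinitely many indices of this piece. If $p\notin E_s$, then \eqref{oldgain} applies. If $p\in E_s$, then by \eqref{vbounds}
\[
u\gtrsim r^{-2d}\nu_s(B(p,r))\quad\text{in }\Omega\cap\overline B(p,r),\qquad r\ge\rho_s,
\]
and \eqref{gain} applies. In both cases the integral in \eqref{complete} over $(0,1/s)$ exceeds a positive number depending only on $m$ and $l$. Hence it diverges. This proves the sufficiency in (iii).

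\subsection{Necessity}

{\bf Negative curvature.} Let $u>0$ solve $Lu=-u^q$ in $\Omega$. Suppose that the integral \eqref{wiener} converges at some $p\in K$. In the notation of Theorem~\ref{upper}, the numbers $\theta_j=m_j^{1/d}/r_j$ are then summable.

The set $\{\varphi_j\ge1/2\}$ has capacity $\lesssim m_j$. By (C6), the directions of the rays from $p$ which meet it have measure $\lesssim\theta_j^{n-1}$. So for large $J$, a set of rays of positive measure avoids all these sets with $j\ge J$. Near $p$, such rays lie in $\Omega$, and on them $u\lesssim f$. By Theorem~\ref{upper} and Lemma~\ref{rays}, one of them reaches $p$ with finite length. Thus $u^{2/d}g$ is not complete.

\medskip\noindent
{\bf Nonnegative curvature.} Let $Lu\ge0$ in $\Omega$, and let $u^{2/d}g$ be complete. We may replace $\Omega$ by one of its components, since this only enlarges $K$.

\step1 We extend $u$ across $K$; compare \cite{SY,MQ}. Write the inequality as $-\Delta u+\mathsf Vu\ge0$, with $\mathsf V$ smooth on $M$. By completeness, there are Lipschitz functions $0\le\chi_l\le1$ with compact support in $\Omega$, such that $\chi_l\to1$ and $|\nabla\chi_l|\le u^{1/d}/l$.

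For $t>0$ put $f=(t-u)_+$ in $\Omega$ and $f=0$ on $K$. Then $\nabla\chi_l\to0$ uniformly on $\{f>0\}$. Testing with $\chi_l^2f$ shows that $\nabla f\in L^2(\Omega)$. Hence $\chi_lf\to f$ in $H^1(M)$.

Now let $0\le\phi\in C^\infty(M)$, and test with $\phi\chi_l\min(f/\eps,1)$. The term containing the gradient of the last factor is nonpositive, and we discard it. Letting $l\to\infty$ and then $\eps\to0$, we find that $u_t=t-f$ satisfies
\[
\int_M\nabla u_t\cdot\nabla\phi+\int_{\{f>0\}}\mathsf Vu\phi\ge0 .
\]
In particular $(-\Delta+C)u_t\ge0$ on $M$, with $C$ independent of $t$. By the weak Harnack inequality, $\int_Mu_t$ is bounded uniformly in $t$. Since $u_t=t$ on $K$, the set $K$ has measure zero, and $u\in L^1(M)$. In the limit $t\to\infty$ we see that $Lu=\mu$ is a nonnegative measure on $M$.

If $\mu=0$, then $u$ is smooth on $M$, and the metric is not complete in $\Omega$. So $\mu\ne0$. Pairing with the positive first eigenfunction of $L$ shows that the first eigenvalue is positive. Thus $Y(M,[g])>0$ and $u=G\mu$.

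\step2 Suppose that $\cW\mu(p)<\infty$ at some $p\in K$. Since $s<n/(n-2)$, Minkowski's inequality gives
\[
\Big(r_l^{-n}\int_{S_l}u^s\Big)^{1/s}\lesssim\int\frac{d\mu(y)}{(r_l+|y-p|)^{2d}} .
\]
So $u$ satisfies \eqref{shell} with $m_j=\mu(B(p,r_j))$. By Lemma~\ref{rays}, almost every short ray from $p$ has finite length. Since $K$ has measure zero, almost every such ray contains a point of $\Omega$. Follow the ray from that point towards $p$ until it first meets $K$. This curve leaves all compact subsets of $\Omega$ and has finite length, a contradiction. Hence $\cW\mu=\infty$ on $K$, and $\cC_*(K)=0$ by (C2).

\step3 Finally, let $M=\Sn$ and let $K$ be one point. After stereographic projection, a solution with $R=1$ is a positive solution of $L_0u=u^q$ in $\Rn$. By \cite{CGS} it is a bubble, whose metric is not complete. This finishes the proof of Theorem~\ref{main}.

\begin{thebibliography}{99}

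\bibitem{AH} D. R. Adams, L. I. Hedberg, {\it Function spaces and potential theory}, Springer, 1996.

\bibitem{AM} P. Aviles, R. McOwen, Complete conformal metrics with negative scalar curvature in compact Riemannian manifolds, Duke Math. J. 56 (1988), 395--398.

\bibitem{Besse} A. L. Besse, {\it Einstein manifolds}, Springer, 1987.

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, {\it Real algebraic geometry}, Springer, 1998.

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem{CM} H. Chen, L. Ma, Complete conformal metrics of constant positive scalar curvature with prescribed isolated singularities, arXiv:2610.31058.

\bibitem{H1} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong, L. Zhang, Isolated singularities of solutions to the Yamabe equation in higher dimensions I, arXiv:2609.28323.

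\bibitem{H2} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong, L. Zhang, Isolated singularities of solutions to the Yamabe equation in higher dimensions II, arXiv:2610.24703.

\bibitem{KV} N. J. Kalton, I. E. Verbitsky, Nonlinear equations and weighted norm inequalities, Trans. Amer. Math. Soc. 351 (1999), 3441--3497.

\bibitem{Kar} A. Karakhanyan, Singular Yamabe problem for scalar flat metrics on the sphere, arXiv:1711.01669.

\bibitem{KN} S. Kato, S. Nayatani, Complete conformal metrics with prescribed scalar curvature on subdomains of a compact manifold, Nagoya Math. J. 132 (1993), 155--173.

\bibitem{KMS} M. Khuri, F. C. Marques, R. Schoen, A compactness theorem for the Yamabe problem, J. Differential Geom. 81 (2009), 143--196.

\bibitem{KWW} M. Khuri, J. Wang, J. Wang, Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities, arXiv:2606.23529.

\bibitem{Lab} D. A. Labutin, Thinness for scalar-negative singular Yamabe metrics, arXiv:math/0506226.

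\bibitem{LP} J. M. Lee, T. H. Parker, The Yamabe problem, Bull. Amer. Math. Soc. 17 (1987), 37--91.

\bibitem{LZ} W. Li, H. Zhang, Singular Yamabe metrics on complements of closed sets, arXiv:2610.21963.

\bibitem{LN} C. Loewner, L. Nirenberg, Partial differential equations invariant under conformal or projective transformations, in {\it Contributions to analysis}, Academic Press, 1974, 245--272.

\bibitem{MQ} S. Ma, J. Qing, Linear potentials and applications in conformal geometry, Anal. PDE 18 (2025), 773--803.

\bibitem{MV} V. G. Maz'ya, I. E. Verbitsky, Capacitary inequalities for fractional integrals, with applications to partial differential equations and Sobolev multipliers, Ark. Mat. 33 (1995), 81--115.

\bibitem{MP1} R. Mazzeo, F. Pacard, A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis, J. Differential Geom. 44 (1996), 331--370.

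\bibitem{MP2} R. Mazzeo, F. Pacard, Constant scalar curvature metrics with isolated singularities, Duke Math. J. 99 (1999), 353--418.

\bibitem{Pac} F. Pacard, The Yamabe problem on subdomains of even-dimensional spheres, Topol. Methods Nonlinear Anal. 6 (1995), 137--150.

\bibitem{Sch} R. Schoen, The existence of weak solutions with prescribed singular behavior for a conformally invariant scalar equation, Comm. Pure Appl. Math. 41 (1988), 317--392.

\bibitem{SY} R. Schoen, S.-T. Yau, Conformally flat manifolds, Kleinian groups and scalar curvature, Invent. Math. 92 (1988), 47--71.

\bibitem{SYmass} R. Schoen, S.-T. Yau, Positive scalar curvature and minimal hypersurface singularities, Surv. Differ. Geom. 24 (2019), 441--480.

\bibitem{Yau} S.-T. Yau, Open problems in geometry, Proc. Sympos. Pure Math. 54, Part 1, Amer. Math. Soc., 1993, 1--28.

\end{thebibliography}

\end{document}
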